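\documentclass[12pt]{amsart}

\usepackage[margin=1in]{geometry}
\usepackage{times}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[colorlinks=true]{hyperref}

\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}
\newtheorem{lem}{Lemma}[section]
\newtheorem{prop}[lem]{Proposition}
\theoremstyle{definition}
\newtheorem{dfn}[lem]{Definition}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CV}{\mathcal{V}}
\newcommand{\CW}{\mathcal{W}}
\newcommand{\un}{\mathbf{1}}
\newcommand{\dee}{\,\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\lcm}{lcm}
\renewcommand{\phi}{\varphi}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{A short proof of the Duffin--Schaeffer conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
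Let $\psi:\N\to\R_{\ge0}$ satisfy $\sum_q\psi(q)\phi(q)/q=\infty$. Koukoulopoulos and Maynard proved that almost every real $\alpha$ then has infinitely many reduced approximations $a/q$ with $|\alpha-a/q|\le\psi(q)/q$. We give a short and self-contained proof, which rests on one inequality for a positive semidefinite sum over least common multiples. It needs no GCD graphs, no zero-one law, no sieve beyond inclusion-exclusion and no estimates for the distribution of primes. The same argument gives the almost sharp variance bound of Koukoulopoulos, Maynard and Yang, with no restriction on the size of $\psi$.
\end{abstract}

\maketitle

\section{Introduction}

Fix a function $\psi:\N\to\R_{\ge0}$. We ask whether a typical real number $\alpha$ satisfies
\begin{equation}\label{eq:approx}
\Big|\alpha-\frac aq\Big|\le\frac{\psi(q)}{q}
\end{equation}
for infinitely many fractions $a/q$. When $q\psi(q)$ is decreasing, Khinchin \cite{Kh} showed that the answer is decided by the divergence of $\sum_q\psi(q)$. Duffin and Schaeffer \cite{DS} found that this criterion fails for general $\psi$, and proposed counting only reduced fractions. Accordingly, put
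\[
S(\alpha;Q):=\#\{(a,q)\in\Z\times\N:\ q\le Q,\ \gcd(a,q)=1,\ \eqref{eq:approx}\text{ holds}\}.
\]
The mean of this function over $\alpha\in[0,1]$ is
\[
\Psi(Q):=2\sum_{q\le Q}\frac{\psi(q)\phi(q)}{q}.
\]
So if $\Psi$ is bounded, almost every $\alpha$ has only finitely many reduced approximations. The converse was conjectured in \cite{DS} and proved by Koukoulopoulos and Maynard \cite{KM}. The purpose of this paper is to give a simpler proof of their theorem.

\begin{thm}[Koukoulopoulos--Maynard]\label{thm:main}
Suppose that $\psi:\N\to\R_{\ge0}$ and that $\sum_{q\ge1}\psi(q)\phi(q)/q$ diverges. Then, for almost every $\alpha\in[0,1]$, there are infinitely many pairs of coprime integers $1\le a\le q$ satisfying \eqref{eq:approx}.
\end{thm}

We obtain it from an estimate for the variance of $S(\alpha;Q)$.

\begin{thm}\label{thm:variance}
Let $0<\eps<1$. Uniformly for all $\psi:\N\to\R_{\ge0}$ and all $Q\ge1$, we have
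\[
\int_0^1\big(S(\alpha;Q)-\Psi(Q)\big)^2\dee\alpha=\Psi(Q)+O_\eps\big(\Psi(Q)^{1+\eps}\big).
\]
\end{thm}

For $\psi\le1/2$, the upper bound here is a theorem of Koukoulopoulos, Maynard and Yang \cite[Theorem 2]{KMY}. Any one value of $\eps$ is enough for Theorem \ref{thm:main}, but the general case costs nothing more.

\medskip

Let us recall how Theorem \ref{thm:main} has been proved so far. The argument of \cite{KM} begins with three earlier results: the zero-one law of Gallagher \cite{Ga}, a sieve bound of Pollington and Vaughan \cite{PV} for the correlation between two denominators, and a separate theorem from \cite{PV} for large values of $\psi$. These reduce the problem to a bound for pairs of integers with a large common divisor. That bound is proved by an iteration on `GCD graphs', followed by an estimate for integers with unusually many prime factors, in the manner of Erd\H os \cite{Er} and Vaaler \cite{Va}.

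Green and Walker \cite{GW} recast the iteration, in a model setting, as the study of a minimal counterexample. Hauke-Treuer, Vazquez and Walker \cite{HVW} extended this to the full problem, and theirs is the simplest previous proof that we know of. It runs an induction on the number of primes, for a statement involving two approximation functions and a set of pairs of integers. It still uses the three results above, a regularisation of the set of pairs, and estimates on the anatomy of integers. Asymptotic formulae for $S(\alpha;Q)$ were obtained in \cite{ABH,HVW,KMY,Vaz} by adding finer correlation estimates to these methods.

Our proof keeps the central idea of \cite{KM}, in the form given to it in \cite{GW,HVW}: in an extremal configuration, the $p$-adic valuations concentrate around those of a single integer. In particular, Proposition \ref{prop:concentration} is a symmetric relative of \cite[Lemma 2.1]{GW}. The recent preprint \cite{OAI}, on inhomogeneous approximation without the coprimality condition, also adapts this idea to a weighted LCM estimate, and it sums over dyadic radii as we do in Section \ref{sec:prelim}. The simplification here comes from three observations.
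\begin{enumerate}
\item The whole error in the correlation of two denominators is bounded by one multiplicative expression. Since the main term is exact and $\psi$ is unrestricted, none of the three results above is needed.
\item This expression is a positive semidefinite kernel. We may therefore work with one set of integers and its subsets, and the Cauchy--Schwarz inequality replaces both the graphs and the induction on primes.
\item The inequality that makes the valuations concentrate also controls the primes at which two denominators differ. This removes the anatomy of integers.
\end{enumerate}

No result from the papers cited is used in the proof. Theorem \ref{thm:main} is deduced from Theorem \ref{thm:variance} in Section \ref{sec:deduction}. Sections \ref{sec:outline} and \ref{sec:structure} are a guide to the proof of Theorem \ref{thm:variance}, which occupies Sections \ref{sec:prelim}--\ref{sec:concentration}.

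\subsection*{Notation}
We reserve $p$ for primes, and $v_p(n)$ is the exponent of $p$ in $n$. The symbol $\un_{\mathcal S}$ equals $1$ if the statement $\mathcal S$ is true and $0$ otherwise. The letters $\CV$ and $\CW$ stand for finite subsets of $\N$, and
\[
\Phi(\CV):=\sum_{q\in\CV}\phi(q),\qquad \CV_{p,i}:=\{q\in\CV:v_p(q)=i\}.
\]
With $\eps$ as in Theorem \ref{thm:variance}, we put $\sigma:=(1-\eps)/2$, so that $0<\sigma<1/2$ and $2-2\sigma=1+\eps$. Constants implied by $\ll$ and $O(\cdot)$ depend on $\sigma$ and on nothing else. A reader interested only in Theorem \ref{thm:main} may take $\sigma=1/4$.

\section{Deduction of Theorem \ref{thm:main} from Theorem \ref{thm:variance}}\label{sec:deduction}

Fix $M\in\N$, and consider the set of $\alpha\in[0,1]$ such that $S(\alpha;Q)\le M$ for all $Q$. By Chebyshev's inequality and Theorem \ref{thm:variance} with $\eps=1/2$, its measure is
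\[
\ll\frac{\Psi(Q)^{3/2}}{(\Psi(Q)-M)^2}\qquad\text{whenever }\Psi(Q)>M.
\]
Since $\Psi(Q)\to\infty$, the set is null. Taking the union over $M$, we see that $S(\alpha;Q)\to\infty$ for almost every $\alpha\in[0,1]$. Each denominator contributes finitely many solutions, so infinitely many denominators occur for such $\alpha$.

Finally, let $(a,q)$ be a coprime solution with $q\ge2$ and $a\notin[1,q]$. Then $a\le-1$ or $a\ge q+1$. Replacing $a$ by $1$ or by $q-1$, respectively, preserves coprimality and does not increase $|\alpha-a/q|$. Theorem \ref{thm:main} follows.\qed

\section{Outline of the proof of Theorem \ref{thm:variance}}\label{sec:outline}

Suppose for illustration that $\psi(q)/q$ equals a constant $\Delta$ on a set $\CV\subseteq[1,Q]$ and vanishes elsewhere, so that $\Psi(Q)=2\Delta\Phi(\CV)$. The differences $b/r-a/q$ are multiples of $1/\lcm(q,r)$. One therefore expects the denominators $q$ and $r$ to behave independently once $\Delta\lcm(q,r)$ is large. Inclusion-exclusion confirms this with relative error $O(w(q,r)(\Delta\lcm(q,r))^{-2\sigma})$, where $w(q,r)$ is a product over the primes with $v_p(q)\ne v_p(r)$. If we ignore $w$, what we need is the inequality
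\begin{equation}\label{eq:model}
\sum_{q,r\in\CV}\frac{\phi(q)\phi(r)}{\lcm(q,r)^{2\sigma}}\ll\Phi(\CV)^{2-2\sigma}.
\end{equation}

To prove it, replace $\CV$ by the subset for which the ratio of the two sides is largest, and split this set according to the value of $v_p$. Different parts are almost orthogonal. Since $2-2\sigma>1$, some part would have a larger ratio than the whole, unless one part $\CV_{p,k_p}$ carries all but a proportion $O(1/p)$ of $\Phi(\CV)$. The pairs with both members outside that part then contribute a proportion $O(p^{2\sigma-2})$ of the sum, and this is summable over $p$. Hence, with $N=\prod_pp^{k_p}$, a typical pair has
\[
\lcm(q,r)=\lcm(q,N)\lcm(r,N)/N.
\]
The variables in \eqref{eq:model} are now separated, and the identity $\sum_{q|m}\phi(q)=m$ finishes the proof. The weight $w$ turns out to be bounded for a typical pair, so it does no harm.

\section{Structure of the paper}\label{sec:structure}

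Section \ref{sec:prelim} reduces Theorem \ref{thm:variance} to Proposition \ref{prop:LCM}, the weighted form of \eqref{eq:model}. Section \ref{sec:extremal} establishes the almost orthogonality and defines extremal sets. Section \ref{sec:reduction} reduces Proposition \ref{prop:LCM} to Proposition \ref{prop:concentration}, which concerns a single prime and is proved in Section \ref{sec:concentration}. The statements depend on each other as follows.
\[
\begin{array}{ccccccc}
\boxed{\text{Proposition \ref{prop:concentration}}}&\longrightarrow&
\boxed{\text{Proposition \ref{prop:LCM}}}&\longrightarrow&
\boxed{\text{Theorem \ref{thm:variance}}}&\longrightarrow&
\boxed{\text{Theorem \ref{thm:main}}}\\[4pt]
\uparrow&\nearrow&&&\uparrow&&\\[4pt]
\boxed{\text{Lemma \ref{lem:orthogonality}}}&&&&\boxed{\text{Lemma \ref{lem:overlap}}}&&
\end{array}
\]

\section{Preliminaries}\label{sec:prelim}

Write $\Delta_q:=\psi(q)/q$, and let
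\[
F_q(\alpha):=\#\{a\in\Z:\gcd(a,q)=1,\ |\alpha-a/q|\le\Delta_q\}.
\]
This function has period $1$ and mean $\mu_q:=2\phi(q)\Delta_q$, and $S(\alpha;Q)=\sum_{q\le Q}F_q(\alpha)$. To describe the correlations of the $F_q$, we set
\begin{equation}\label{eq:w}
w_p:=\min\{1+4p^{2\sigma-1},\,p^{\sigma/2}\},\qquad w(q,r):=\prod_pw_p^{|v_p(q)-v_p(r)|},
\end{equation}
and
\[
K(q,r):=\frac{\phi(q)\phi(r)\,w(q,r)}{\lcm(q,r)^{2\sigma}}.
\]
Observe that $1\le w_p\le5$, and that $w_p=1+4p^{2\sigma-1}$ for all but $O(1)$ primes.

\begin{lem}[Correlation of two denominators]\label{lem:overlap}
If $\Delta_q,\Delta_r>0$, then
\[
\int_0^1F_q(\alpha)F_r(\alpha)\dee\alpha=\mu_q\mu_r+\un_{q=r}\,\mu_q+O\bigg(\frac{\Delta_q\Delta_r\,K(q,r)}{\max\{\Delta_q,\Delta_r\}^{2\sigma}}\bigg).
\]
\end{lem}

The proof starts from the same exact formula as those in \cite{PV,ABH,KMY}. The difference is that the bound \eqref{eq:riemann} lets us keep every term of the inclusion-exclusion.

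\begin{proof}
Put $L=\lcm(q,r)$, $\Delta=\max\{\Delta_q,\Delta_r\}$ and $I=4\Delta_q\Delta_r$. Let $T(x)$ be the length of $[-\Delta_q,\Delta_q]\cap[x-\Delta_r,x+\Delta_r]$. The function $T$ is even and is non-increasing on $[0,\infty)$. Its integral is $I$, and $T(0)=I/(2\Delta)$. For $y>0$, monotonicity gives $\sum_{m\ge1}T(my)\le I/(2y)\le\sum_{m\ge0}T(my)$, and so
\begin{equation}\label{eq:riemann}
0\le\frac Iy-\sum_{m\ne0}T(my)\le\min\Big\{\frac Iy,\frac I\Delta\Big\}\le\frac Iy\Big(\frac y\Delta\Big)^{2\sigma}.
\end{equation}

By periodicity,
\begin{equation}\label{eq:unfold}
\int_0^1F_q(\alpha)F_r(\alpha)\dee\alpha
=\sum_{\substack{1\le a\le q\\ \gcd(a,q)=1}}\ \sum_{\substack{b\in\Z\\ \gcd(b,r)=1}}T\Big(\frac br-\frac aq\Big)
=\sum_{c\in\Z}R(c)\,T\Big(\frac cL\Big),
\end{equation}
where $R(c)$ is the number of pairs of reduced classes $a\bmod q$ and $b\bmod r$ such that $bL/r-aL/q\equiv c\pmod L$. Reduced fractions that agree modulo $1$ have the same denominator, so the term $c=0$ equals $\un_{q=r}\,\mu_q$.

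By the Chinese remainder theorem, $R(c)$ is a product of local counts over the primes $p|L$. Let $i\le j$ be the numbers $v_p(q),v_p(r)$ in increasing order. After multiplying the variables by units, the local count is the number of pairs of units $u\bmod p^i$ and $u'\bmod p^j$ with $p^{j-i}u+u'\equiv c\pmod{p^j}$. This is $\phi(p^i)(1-\un_{p|c})$ if $i<j$, and it is $p^{j-1}(p-2+\un_{p|c})$ if $i=j$. Taking out the factor $\phi(p^i)\phi(p^j)/p^j$, we obtain
\[
R(c)=\frac{\phi(q)\phi(r)}{L}\prod_{p|L}(A_p+B_p\un_{p|c}),
\]
where
\[
(A_p,B_p)=\begin{cases}
\big(\frac p{p-1},\,-\frac p{p-1}\big)&\text{if }v_p(q)\ne v_p(r),\\[4pt]
\big(1-\frac1{(p-1)^2},\,\frac p{(p-1)^2}\big)&\text{if }v_p(q)=v_p(r).
\end{cases}
\]
In both cases $A_p\ge0$ and $A_p+B_p/p=1$. Moreover, $A_p+|B_p|p^{2\sigma-1}$ is at most $1+4p^{2\sigma-1}$ in the first case, and at most $1+4p^{2\sigma-2}$ in the second. Expand the product over $p|L$ as $\sum_{d|L}\xi_d\un_{d|c}$, with $\xi_d=0$ unless $d$ is square-free. Since $\prod_p(1+4p^{2\sigma-2})$ converges, we have
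\[
\sum_{d|L}\frac{\xi_d}d=1
\qquad\text{and}\qquad
\sum_{d|L}|\xi_d|\,d^{2\sigma-1}=\prod_{p|L}\big(A_p+|B_p|p^{2\sigma-1}\big)\ll w(q,r).
\]
Applying \eqref{eq:riemann} with $y=d/L$, we find that the terms $c\ne0$ of \eqref{eq:unfold} add up to
\begin{align*}
\frac{\phi(q)\phi(r)}L\sum_{d|L}\xi_d\sum_{m\ne0}T\Big(\frac{md}L\Big)
&=I\phi(q)\phi(r)\sum_{d|L}\frac{\xi_d}d\bigg(1+O\Big(\frac{d^{2\sigma}}{(L\Delta)^{2\sigma}}\Big)\bigg)\\
&=\mu_q\mu_r+O\big(I\Delta^{-2\sigma}K(q,r)\big).\qedhere
\end{align*}
\end{proof}

The lemma leads us to the sums
\[
E(\CV,\CW):=\sum_{q\in\CV}\sum_{r\in\CW}K(q,r),\qquad E(\CV):=E(\CV,\CV),
\]
which do not involve $\psi$.

\begin{prop}[LCM sum bound]\label{prop:LCM}
For all finite sets $\CV,\CW\subset\N$, we have
\[
E(\CV,\CW)\ll\big(\Phi(\CV)\Phi(\CW)\big)^{1-\sigma}.
\]
\end{prop}

We shall twice use the following consequence of $2z_iz_j\le z_i^2+z_j^2$. If $0<\rho<1$ and $(z_i)_{i\in\Z}$ is a finitely supported real sequence, then
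\begin{equation}\label{eq:schur}
\sum_{i,j}\rho^{|i-j|}z_iz_j\le\frac{1+\rho}{1-\rho}\sum_iz_i^2.
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:variance} assuming Proposition \ref{prop:LCM}]
If $\Delta_q=0$, then $F_q=0$ almost everywhere, so such $q$ may be ignored. For $i\in\Z$, let
\[
\CV_i=\{q\le Q:2^i\le\Delta_q<2^{i+1}\}\qquad\text{and}\qquad m_i=2^i\Phi(\CV_i),
\]
so that $\sum_im_i\le\Psi(Q)$. Summing Lemma \ref{lem:overlap} over $q$ and $r$ gives
\[
\int_0^1S(\alpha;Q)^2\dee\alpha-\Psi(Q)^2-\Psi(Q)\ll\sum_{i,j}2^{i+j-2\sigma\max\{i,j\}}E(\CV_i,\CV_j).
\]
Now $2\max\{i,j\}=i+j+|i-j|$. By Proposition \ref{prop:LCM} and \eqref{eq:schur}, the right side is therefore
\[
\ll\sum_{i,j}2^{-\sigma|i-j|}(m_im_j)^{1-\sigma}\ll\sum_im_i^{2-2\sigma}\le\Psi(Q)^{2-2\sigma}=\Psi(Q)^{1+\eps}.
\]
Since $S(\alpha;Q)$ has mean $\Psi(Q)$, this is the assertion of the theorem.
\end{proof}

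It remains to prove Proposition \ref{prop:LCM}.

\section{Positivity and extremal sets}\label{sec:extremal}

Put $\rho_p:=w_pp^{-\sigma}$. It follows from \eqref{eq:w} that
\begin{equation}\label{eq:rho}
0<\rho_p\le2^{-\sigma/2}<1\qquad\text{and}\qquad\rho_p\le5p^{-\sigma}.
\end{equation}
Since $\lcm(q,r)^2=qr\prod_pp^{|v_p(q)-v_p(r)|}$, our kernel can be written as
\begin{equation}\label{eq:kernel}
K(q,r)=\frac{\phi(q)}{q^\sigma}\cdot\frac{\phi(r)}{r^\sigma}\prod_p\rho_p^{|v_p(q)-v_p(r)|}.
\end{equation}
Kernels of this shape are positive semidefinite. This fact is familiar in the theory of GCD sums (see \cite{ABS}), and the factorisation we use to prove it goes back to Smith \cite{Sm}.

\begin{lem}[Almost orthogonality]\label{lem:orthogonality}
For all finite $\CV,\CW\subset\N$, all primes $p$ and all $i,j\ge0$:
\begin{enumerate}
\item[(a)] $E(\CV,\CW)\le E(\CV)^{1/2}E(\CW)^{1/2}$;
\item[(b)] $E(\CV_{p,i},\CV_{p,j})\le\rho_p^{|i-j|}E(\CV_{p,i})^{1/2}E(\CV_{p,j})^{1/2}$.
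\end{enumerate}
\end{lem}

\begin{proof}
Let $\rho(n)=\prod_p\rho_p^{v_p(n)}$, and let $h$ be the multiplicative function with $h(p^k)=\rho_p^{-2k}-\rho_p^{-2k+2}\ge0$ for $k\ge1$. Then
\[
\prod_p\rho_p^{|v_p(q)-v_p(r)|}=\frac{\rho(q)\rho(r)}{\rho(\gcd(q,r))^2}=\rho(q)\rho(r)\sum_{d|q,\ d|r}h(d).
\]
Inserting this in \eqref{eq:kernel}, we get
\[
E(\CV,\CW)=\sum_{d\ge1}h(d)\bigg(\sum_{q\in\CV,\ d|q}\frac{\phi(q)\rho(q)}{q^\sigma}\bigg)\bigg(\sum_{r\in\CW,\ d|r}\frac{\phi(r)\rho(r)}{r^\sigma}\bigg),
\]
and (a) follows from the Cauchy--Schwarz inequality.

This argument used only that the numbers $\rho_p$ lie in $(0,1]$. So (a) also holds for the sum $E'$ obtained on replacing $\rho_p$ by $1$ in \eqref{eq:kernel} at the one prime $p$ of the statement. We have $E(\CV_{p,i},\CV_{p,j})=\rho_p^{|i-j|}E'(\CV_{p,i},\CV_{p,j})$ for all $i$ and $j$, including $i=j$, and (b) follows.
\end{proof}

We borrow the word `quality' from \cite{KM} for the ratio that we wish to bound. Extremal sets play the part of the maximal GCD graphs of \cite{KMY}.

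\begin{dfn}[Quality, extremal sets and random pairs]
Let $\CV$ be non-empty. Its \emph{quality} is $\kappa(\CV):=E(\CV)/\Phi(\CV)^{2-2\sigma}$. We call $\CV$ \emph{extremal} if none of its non-empty subsets has larger quality, that is, if
\begin{equation}\label{eq:extremal}
\frac{E(\CW)}{E(\CV)}\le\bigg(\frac{\Phi(\CW)}{\Phi(\CV)}\bigg)^{2-2\sigma}\qquad\text{for all }\CW\subseteq\CV.
\end{equation}
A \emph{random pair} from $\CV$ takes each value $(q,r)\in\CV^2$ with probability $K(q,r)/E(\CV)$. We write $\PP$ and $\EE$ for the corresponding probability and expectation.
\end{dfn}

\section{Reduction to concentration at a single prime}\label{sec:reduction}

All that we need to know about extremal sets is contained in the next statement.

\begin{prop}[Concentration of valuations]\label{prop:concentration}
Let $(q,r)$ be a random pair from an extremal set $\CV$. Given a prime $p$, choose $k_p\ge0$ so that $\Phi(\CV_{p,k_p})$ is as large as possible. Then:
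\begin{enumerate}
\item[(a)] $\PP\big(v_p(q)\ne k_p\text{ and }v_p(r)\ne k_p\big)\ll p^{2\sigma-2}$;
\item[(b)] $\EE\,|v_p(q)-v_p(r)|\ll1/p$.
\end{enumerate}
\end{prop}

\begin{proof}[Proof of Proposition \ref{prop:LCM} assuming Proposition \ref{prop:concentration}]
By Lemma \ref{lem:orthogonality}(a), it is enough to show that $\kappa(\CV)\ll1$ for every non-empty $\CV$. Since $2\sigma-2<-1$, we can fix $P$, depending only on $\sigma$, such that the upper bounds in Proposition \ref{prop:concentration}(a) for the primes $p>P$ add up to at most $1/3$.

\medskip
\noindent\emph{Stage 1: Passing to an extremal set.}
For any prime $p$, Lemma \ref{lem:orthogonality}(b), \eqref{eq:schur} and \eqref{eq:rho} give
\[
E(\CV)\ll\sum_iE(\CV_{p,i})=\sum_i\kappa(\CV_{p,i})\Phi(\CV_{p,i})^{2-2\sigma}\le\Phi(\CV)^{2-2\sigma}\max_i\kappa(\CV_{p,i}),
\]
where $i$ runs over the indices with $\CV_{p,i}\ne\emptyset$. Thus we lose only a bounded factor in the quality on replacing $\CV$ by a suitable $\CV_{p,i}$. We do this for each $p\le P$ in turn, and then pass to a non-empty subset of largest quality. We may therefore assume that $\CV$ is extremal, and that $v_p$ is constant on $\CV$ for each $p\le P$.

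\medskip
\noindent\emph{Stage 2: Separating the variables.}
Let $(q,r)$ be a random pair from $\CV$, let $k_p$ be as in Proposition \ref{prop:concentration}, and put $N=\prod_pp^{k_p}$. The product is finite, because $k_p=0$ when $p$ divides no element of $\CV$. If $p\le P$, then $v_p=k_p$ throughout $\CV$. So, by the choice of $P$, with probability at least $2/3$ we have $k_p\in\{v_p(q),v_p(r)\}$ for every prime $p$. When this happens, a comparison of valuations shows that
\begin{equation}\label{eq:split}
\lcm(q,r)=\frac{\lcm(q,N)\lcm(r,N)}N=\sqrt{H(q)H(r)},\qquad\text{where }H(n):=\frac{\lcm(n,N)^2}N.
\end{equation}

Next, since $0\le\log w_p\le4p^{2\sigma-1}$, Proposition \ref{prop:concentration}(b) gives
\[
\EE\log w(q,r)=\sum_p(\log w_p)\,\EE\,|v_p(q)-v_p(r)|\ll\sum_pp^{2\sigma-2}\ll1.
\]
By Markov's inequality, there is a constant $C=C(\sigma)$ such that $w(q,r)\le C$ with probability at least $2/3$. The pairs satisfying both this bound and \eqref{eq:split} thus contribute at least a third of $E(\CV)$. Hence
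\begin{equation}\label{eq:separated}
E(\CV)\le3C\bigg(\sum_{q\in\CV}\frac{\phi(q)}{H(q)^\sigma}\bigg)^2.
\end{equation}

\medskip
\noindent\emph{Stage 3: Counting.}
Let $t>0$. If $H(q)\le t$, then $\lcm(q,N)=Nn$ for some integer $n\le\sqrt{t/N}$. Consequently,
\begin{equation}\label{eq:count}
\sum_{q:\,H(q)\le t}\phi(q)\le\sum_{n\le\sqrt{t/N}}\ \sum_{q|Nn}\phi(q)=\sum_{n\le\sqrt{t/N}}Nn\le t.
\end{equation}
List the elements $q_1,q_2,\dots$ of $\CV$ so that $H(q_1)\le H(q_2)\le\cdots$, and put $t_j=\phi(q_1)+\dots+\phi(q_j)$, with $t_0=0$. By \eqref{eq:count} we have $t_j\le H(q_j)$, and so
\[
\sum_{q\in\CV}\frac{\phi(q)}{H(q)^\sigma}\le\sum_{j=1}^{\#\CV}\frac{t_j-t_{j-1}}{t_j^\sigma}\le\int_0^{\Phi(\CV)}\frac{\mathrm{d}t}{t^\sigma}=\frac{\Phi(\CV)^{1-\sigma}}{1-\sigma}.
\]
Together with \eqref{eq:separated}, this shows that $\kappa(\CV)\ll1$.
\end{proof}

Only Proposition \ref{prop:concentration} is still to be proved.

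\section{Proof of Proposition \ref{prop:concentration}}\label{sec:concentration}

Write $k=k_p$ and $X=|v_p(q)-v_p(r)|$, and put
\[
\beta_i=\frac{\Phi(\CV_{p,i})}{\Phi(\CV)},\qquad z_i=\beta_i^{1-\sigma},\qquad\eta=1-\beta_k=\sum_{i\ne k}\beta_i.
\]
Lemma \ref{lem:orthogonality}(b) and \eqref{eq:extremal} imply that
\begin{equation}\label{eq:joint}
\PP\big(v_p(q)=i,\ v_p(r)=j\big)=\frac{E(\CV_{p,i},\CV_{p,j})}{E(\CV)}\le\rho_p^{|i-j|}z_iz_j.
\end{equation}
The numbers $\beta_i$ add up to $1$, and the largest of them is $1-\eta$. Therefore
\begin{equation}\label{eq:diagonal}
\PP(X=0)\le\sum_iz_i^2\le(1-\eta)^{1-2\sigma}\le1-(1-2\sigma)\eta.
\end{equation}

Now let $n\ge1$. We have $\sum_iz_i^2\le1$ and $\sum_{i\ne k}z_i^2\le\eta^{2-2\sigma}$. By \eqref{eq:joint} and the Cauchy--Schwarz inequality,
\[
\PP(X=n)\le2\rho_p^n\bigg(z_kz_{k+n}+\sum_{i\ne k}z_iz_{i+n}\bigg)\le4\rho_p^n\,\eta^{1-\sigma}.
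\]
Combining this with \eqref{eq:diagonal} and \eqref{eq:rho}, we arrive at
\[
(1-2\sigma)\eta\le\PP(X\ge1)\le\EE X\le4\eta^{1-\sigma}\sum_{n\ge1}n\rho_p^n\ll\eta^{1-\sigma}p^{-\sigma}.
\]
Comparing the two ends of this chain shows that $\eta\ll1/p$. The chain then gives $\EE X\ll1/p$, which is (b). Finally, \eqref{eq:extremal} shows that the probability in (a) is
\[
\frac{E(\CV\setminus\CV_{p,k})}{E(\CV)}\le\eta^{2-2\sigma}\ll p^{2\sigma-2}.
\]
Proposition \ref{prop:concentration} is proved, and with it Theorems \ref{thm:main} and \ref{thm:variance}.\qed

\section{Concluding remarks}

It is explained in \cite[Section 15]{KM} that an argument of this kind has to exploit the totient weights. In the proof of Proposition \ref{prop:LCM} this happens exactly once, in \eqref{eq:count}, through the identity $\sum_{q|m}\phi(q)=m$. The same property of $\phi$ is singled out in \cite[Theorem 1.7]{HVW}. The proposition would be false with $q$ in place of $\phi(q)$. Indeed, the set of divisors of $m$ would then have quality at least $(\sum_{q|m}q/m)^{2\sigma}$, which is unbounded. With the totient weights, the same set has $\Phi(\CV)=m$ and $E(\CV)\ge m^{2-2\sigma}$, so the exponent in Proposition \ref{prop:LCM} cannot be lowered.

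The unweighted inequality \eqref{eq:model} can also be deduced from \cite[Theorem 1.7]{HVW}, by summing over dyadic ranges of $\lcm(q,r)$, and we do not claim it as new. What we have added is a direct proof that tolerates the weight $w$, and the observation that the weighted inequality gives Theorem \ref{thm:variance} at once.

\end{document}
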